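\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Ramanujan--Petersson bound on random surfaces]
{The Ramanujan--Petersson bound \\ on random hyperbolic surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sarnak suggested that the Ramanujan--Petersson bound might hold for all cofinite
Fuchsian groups, arithmetic or not. We prove it for typical groups of large
genus, up to an exponent that tends to zero with the genus. With high
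probability for the Weil--Petersson measure, every cusp form on a surface of
genus $g$ has normalized Fourier coefficients of size at most
$n^{O(\log\log g/\log g)}$. The exponent previously known for these groups is
$\frac13$. More generally, multiplying the coefficients of prescribed
trigonometric polynomials by those of the form barely increases their sup
norms. We deduce cancellation along the primes, and the exponent $\frac16+o(1)$
for the associated $L$-functions on the critical line.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X=\Gamma\backslash\HH$ be a hyperbolic surface of finite area, with genus
$g$ and $p\geq1$ cusps. Here $\HH$ is the upper half-plane, with hyperbolic
distance $\dist$, and $\Gamma$ is a torsion-free lattice in
$G=\mathrm{PSL}_2(\R)$. Once a cusp has been chosen, we conjugate $\Gamma$ so
that this cusp is at $\infty$ and its stabilizer $\Gamma_\infty$ is generated
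by $z\mapsto z+1$.

We write $e(z)=e^{2\pi iz}$. The constant in $O(\cdot)$ is absolute, unless a
subscript indicates otherwise. The constant in $\ll$ may depend on the objects
that have been fixed, such as the surface and the automorphic form.

\subsection{Fourier coefficients of automorphic forms}

By a \emph{form} on $X$ we mean a holomorphic cusp form of even weight
$\kappa\geq2$, a Maass cusp form, or an Eisenstein series $E(\cdot,\frac12+it)$
with $t$ real. The normalized Fourier coefficients $\lambda_f(n)$ of a form $f$
are defined, in the holomorphic and non-holomorphic cases respectively, by
\[
 f(z)=\sum_{n\geq1}\lambda_f(n)\,n^{\frac{\kappa-1}2}e(nz),\qquad
 f(x+iy)=f_0(y)+\sum_{n\neq0}\lambda_f(n)\sqrt y\,K_{it}(2\pi|n|y)\,e(nx).
\]
In the second case $\bar f$ is also a form, so it is enough to consider
$n\geq1$.

The Ramanujan--Petersson bound is the estimate $\lambda_f(n)\ll n^\varepsilon$
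for every $\varepsilon>0$. For non-arithmetic groups it was once suspected that
Hecke's trivial exponent $\frac12$ could be sharp. Sarnak suggested, on the
contrary, that the Ramanujan--Petersson bound might hold for general lattices
(see \cite[\S0.7]{BR}). The main known results are the following.
\begin{itemize}
\item For congruence subgroups of the modular group, the bound holds for
  holomorphic cusp forms \cite{De}, and the exponent $\frac7{64}+\varepsilon$
  is known for Maass cusp forms \cite{KS}.
\item For other subgroups of finite index of the modular group, the
  Rankin--Selberg method gives the exponent $\frac3{10}$ for holomorphic cusp
  forms \cite{Se}.
\item For general lattices, Good \cite{Go1} obtained the exponent $\frac13$ for
  holomorphic cusp forms of weight larger than $2$. After work of Sarnak
  \cite{Sa} and Petridis \cite{Pe}, Bernstein and Reznikov \cite{BR} obtained
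  $\frac13+\varepsilon$ for Maass cusp forms. General lattices are also the
  subject of the preprint \cite{Pre}, which we do not use.
\end{itemize}
The method of \cite{Go1,BR} cannot go below $\frac14$, even if one assumes the
Lindel\"of hypothesis for the Rankin--Selberg series \cite[\S0.7]{BR}.

\subsection{Random hyperbolic surfaces with cusps}

A non-arithmetic group has no Hecke operators, but it can usually be deformed,
and we will average over its deformations. Let $\mathcal M_{g,p}$ be the moduli
space of hyperbolic surfaces of genus $g$ with $p$ labelled cusps. Its
Weil--Petersson volume $V_{g,p}$ is finite, and a \emph{random surface} is one
sampled from the normalized volume, as in \cite{Mi2}. The words \emph{almost
every} refer to the same measure, which has a smooth positive density in any
chart of Teichm\"uller space.

\subsection{Geometry of random surfaces}

We need only one geometric assumption. Say that $X$ is \emph{$L$-tangle-free}
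if, for every $z\in\HH$, the elements $\gamma\in\Gamma$ with
$\dist(z,\gamma z)\leq L$ generate a cyclic group. Short closed geodesics are
allowed. This is a variant of the condition of Monk and Thomas \cite{MT}, whose
argument for closed surfaces adapts as follows.

\begin{prop}\label{prop:tf}
Fix $p\geq1$. For $g\geq2$ and $L\geq1$, a random surface in
$\mathcal M_{g,p}$ is $L$-tangle-free with probability $1-O_p(L^6e^{2L}/g)$.
\end{prop}

There are also explicit examples. The principal congruence subgroup $\Gamma(M)$
is $L$-tangle-free when $M>2+2\cosh2L$. Indeed, if two non-commuting elements
moved a point by at most $L$, the trace of their commutator would be different
from $2$, congruent to $2$ modulo $M$, and at most $2\cosh2L$ in absolute
value.

\subsection{Fourier coefficients on random surfaces}

\subsubsection*{Individual coefficients}

Our first main result is the following.

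\begin{theo}\label{theo:ram}
There is an absolute constant $C$ with the following property. Fix $p\geq1$ and
let $g$ be large. For all $X\in\mathcal M_{g,p}$ outside a set of probability
$O_p(g^{-1/3})$, every form $f$ on $X$ satisfies, at every cusp,
\[
 \lambda_f(n)\ll n^{C\log\log g/\log g}\qquad\text{for all }n\geq1.
\]
\end{theo}

To our knowledge, no non-arithmetic lattice was known on which all forms admit
an exponent smaller than $\frac14$.

\subsubsection*{Sums of coefficients}

Theorem~\ref{theo:ram} is a special case of our second main result. It says
that a uniform bound for an exponential sum survives, up to a small power, when
the coefficients $\lambda_f(n)$ are inserted.

\begin{theo}\label{theo:transfer}
There is an absolute constant $L_0$ with the following property. Let
$L\geq L_0$ and $\theta=400(\log L)/L$. Fix any sequence of trigonometric
polynomials
\[
 P_j(\alpha)=\sum_{1\leq n\leq N_j}c_j(n)\,e(n\alpha),\qquad j\geq1.
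\]
Then every $L$-tangle-free surface has a neighbourhood in $\mathcal M_{g,p}$ in
which, for almost every surface, every form $f$ satisfies, at every cusp,
\[
 \sup_{\alpha\in\R}\Big|\sum_{n\leq N_j}c_j(n)\,\lambda_f(n)\,e(n\alpha)\Big|
 \ll(jN_j)^{\theta}\,\|P_j\|_\infty\qquad\text{for all }j\geq1.
\]
In particular, this holds for almost every $L$-tangle-free surface.
\end{theo}

The exceptional null set and the implied constant depend on the sequence
$(P_j)$. Here are two applications, with $L$ and $\theta$ as in the theorem.

\begin{coro}\label{coro:primes}
Fix a bounded sequence $c(n)$, for instance the M\"obius function or the
indicator function of the primes. On almost every $L$-tangle-free surface,
every cusp form $f$ satisfies
\[
 \sup_{\alpha\in\R}\Big|\sum_{n\leq x}c(n)\,\lambda_f(n)\,e(n\alpha)\Big|
 \ll x^{\frac34+3\theta}\qquad\text{for }x\geq1.
\]
\end{coro}

For the second application, conjugate $\Gamma$ by a translation so that $0$ is
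a parabolic fixed point. If $f$ is a holomorphic cusp form, Hecke's series
$\mathcal L(s,f)=\sum\lambda_f(n)n^{-s}$ is then entire and has a functional
equation of degree two.

\begin{coro}\label{coro:L}
On almost every $L$-tangle-free surface, every holomorphic cusp form $f$
satisfies $\mathcal L(\frac12+it,f)\ll(1+|t|)^{\frac16+5\theta}$ for $t\in\R$.
\end{coro}

For comparison, Good \cite{Go2} proved the exponent $\frac13$ for the modular
group, and it has only recently been lowered, by a small amount \cite{HMSS}.

\subsubsection*{The method}

We express Fourier coefficients as exponential sums over an orbit of $\Gamma$,
and we bound high moments of these sums over Teichm\"uller space. Several
ingredients have precedents. Splitting a sum over $\Gamma$ according to the
injectivity radius, and estimating the rare thin part crudely, is how the
geometric side of the trace formula is treated in \cite{LS,Mo}. We do this at
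every scale. In the thick part we use the fact that a Poincar\'e series cannot
vanish if most of the mass of its seed lies in an embedded set (compare
\cite{Mu}). The resulting orthogonality is of the type surveyed in \cite{Pi},
and we iterate it across scales as in the theory of decoupling \cite{BD}.

\subsubsection*{Perspectives}

Our results do not prove the full Ramanujan--Petersson bound for any one group,
since in a fixed genus our exponent is small but positive. They give no
explicit group with this exponent, and the implied constants are not effective.
We leave open whether the bound $n^\varepsilon$ holds for every $\varepsilon>0$
on almost every surface of a fixed genus.

\subsection*{Organization of the paper}

Section~\ref{sec:tf} contains the proof of Proposition~\ref{prop:tf}.
Theorems~\ref{theo:ram} and~\ref{theo:transfer} are proved in
Section~\ref{sec:main}, and the two corollaries in Section~\ref{sec:coro}.

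\section{Random surfaces with cusps are tangle-free}\label{sec:tf}

\begin{proof}[Proof of Proposition~\ref{prop:tf}]
Suppose that $X$ is not $L$-tangle-free. Abelian subgroups of $\Gamma$ are
cyclic, so there are two non-commuting geodesic loops of length at most $L$
with the same base point. Their union is a finite graph. Among the free
generators given by a spanning tree of this graph, two have non-commuting
images in $\Gamma$. We thus obtain a connected subgraph of rank two and length
at most $2L$, whose fundamental group has non-abelian image. As $\Gamma$ is
free, this image is free of rank two, so the subgraph is $\pi_1$-injective.

Take a regular neighbourhood of the subgraph and straighten its boundary. The
result is a pair of pants or a one-holed torus, bounded by cusps and by simple
closed geodesics of total length at most $4L$. If two boundary geodesics of the
pair of pants coincide, it closes up to a one-holed torus.

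We bound the expected number of such subsurfaces with Mirzakhani's integration
formula \cite{Mi1} and the inequality
$V_{g',p'}(\ell_1,\dots,\ell_{p'})\leq e^{(\ell_1+\dots+\ell_{p'})/2}V_{g',p'}$
for surfaces with boundary \cite{Mi2}. This gives
\[
 O\Big(\frac{L^6e^{2L}}{V_{g,p}}\sum\prod_iV_{g_i,p_i}\Big).
\]
The sum is over topological types, and $(g_i,p_i)$ are the signatures of the
components of the complement, of which there are at most three.

Put $M=2g-2+p$ and $M_i=2g_i-2+p_i$. Then $\sum M_i=M-1$, and there are
$O_p(1)$ types with given $(M_i)$. By \cite[Theorem~1.2]{MZ}, for $p'\leq p+3$,
\[
 V_{g',p'}\asymp_p v(2g'-2+p'),\qquad v(M)=(M-1)!\,(4\pi^2)^MM^{-1/2}.
\]
Since $v(M_1)v(M_2)\leq\sqrt2\,v(M_1+M_2)/(M_1+M_2-1)$, the sum over types is
$O_p(v(M-1))=O_p(V_{g,p}/g)$. Markov's inequality ends the proof.
\end{proof}

\section{Proof of Theorems~\ref{theo:ram} and~\ref{theo:transfer}}
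\label{sec:main}

Fix an $L$-tangle-free surface $X=\Gamma\backslash\HH$ and one of its cusps.
Let $K$ be the largest power of $2$ such that $31\log K\leq L$, and put
\[
 \delta=\frac{32\log L}{L},\qquad q=\lceil4/\delta\rceil.
\]
If $L_0$ is large enough, then $X$ is not a thrice-punctured sphere, $K$ is as
large as we wish, and
\begin{equation}\label{eq:par}
 \delta\leq\tfrac1{10},\qquad q\leq K,\qquad
 \delta^{-1}K^{-\delta}\leq\frac1{32\log L}.
\end{equation}
Throughout this section, $N$ is a power of $2$ that is large in terms of the
fixed objects. Implied constants may depend on $X$ and $L$, but never on $N$.

\subsection{Poincar\'e series, test function and sketch of the proof}

\subsubsection*{Forms as functions on the group}

Let $a(x,y)$ denote the map $z\mapsto x+yz$. Each $h\in G$ can be written
uniquely as $a(x,y)k$ with $y>0$ and $k\in\mathrm{PSO}_2$, and Haar measure is
$y^{-2}\dd x\dd y\dd k$. We measure the depth in the cusps by
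\[
 \omega_\Gamma(h)=\#\{\gamma\in\Gamma:\dist(hi,\gamma hi)\leq1\}.
\]
This function is bounded on compact sets, and comparable to $Y$ at height
$Y\geq1$ in a cusp of width one. Covering a ball by sets of diameter $1$, we
see that any ball of radius $R$ contains $O_R(\omega_\Gamma(h))$ points of the
orbit $\Gamma hi$.

A form $f$ lifts to a function $\varphi$ on $\Gamma\backslash G$ such that
$|\varphi|\ll\omega_\Gamma^{1/2}$ and
\[
 \varphi(a(x,y)k)=\varphi_0(y,k)
 +\sum_{n\neq0}\frac{\lambda_f(n)}{\sqrt{|n|}}\,W(|n|y,k)\,e(nx).
\]
Here $W(y,k)$ is either $y^{\kappa/2}e^{-2\pi y}$ times a character of $k$, or
$\sqrt y\,K_{it}(2\pi y)$. In the first case we set $\lambda_f(n)=0$ for $n<0$.

\subsubsection*{The test function}

Fix $\psi\in C_c^\infty((0,\infty)\times\mathrm{PSO}_2)$. Let
$P(\alpha)=\sum_{N\leq n<2N}c(n)e(n\alpha)$ satisfy $\|P\|_\infty\leq1$, and
set
\[
 \Psi_\alpha(a(x,y)k)=\sqrt y\sum_nc(n)\,\psi(ny,k)\,e(n(\alpha-x)),\qquad
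 \Pi^\Gamma_\alpha(h)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}
 \Psi_\alpha(\gamma h).
\]
Unfolding gives
\begin{equation}\label{eq:unfold}
 \int_{\Gamma\backslash G}\varphi\,\Pi^\Gamma_\alpha
 =\Big(\int W\psi\,\frac{\dd y\dd k}{y^{3/2}}\Big)
 \sum_nc(n)\,\lambda_f(n)\,e(n\alpha).
\end{equation}
This identity holds for every lattice normalized as above. It reduces the
problem to a bound on the Poincar\'e series, which does not involve $f$.

\subsubsection*{Sketch of the proof}

\begin{itemize}
\item We parametrize the groups near $\Gamma$ by quasiconformal maps $w_u$
  (Section~\ref{sec:def}). The Poincar\'e series then becomes an exponential
  sum with phases $nw_u(x)$, where $x\in[0,1)$.
\item We split this sum along dyadic intervals (Section~\ref{sec:sum}). If the
  injectivity radius above an interval is large, its subintervals can be moved
  independently, and their contributions are orthogonal. The other intervals
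  are so rare that the triangle inequality suffices.
\item We apply the resulting estimate to an orbit of $\Gamma$
  (Section~\ref{sec:orbit}), and pass from moments to almost every surface
  (Section~\ref{sec:end}).
\end{itemize}

\subsection{The deformation}\label{sec:def}

Let $D=6g-6+2p$. Choose bounded $\Gamma$-invariant Beltrami coefficients
$\mu_1,\dots,\mu_D$ on $\HH$ that form a real basis of the tangent space to
Teichm\"uller space. Extend them to $\C$ by
$\mu_j(\bar z)=\overline{\mu_j(z)}$. For small $u\in\C^D$, let $w_u$ be the
quasiconformal homeomorphism of the sphere that has coefficient $\sum u_j\mu_j$
and fixes $0,1,\infty$.

We work in the complex ball $|u|<3\rho$, where $\rho>0$ is small in terms of
$X$ and $L$. The real ball of radius $\rho$ is denoted by $U$. We use the
following standard facts \cite[Chapters~III, V and~VI]{Ah}, \cite{AB}.

\begin{itemize}
\item[(Q1)] The value $w_u(z)$ is holomorphic in $u$, and
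  $w_u(z+1)=w_u(z)+1$. For real $u$, the map $w_u$ preserves $\HH$ and is
  increasing on $\R$. The groups $\Gamma_u=w_u\Gamma w_u^{-1}$, with $u$ real,
  form a smooth chart of Teichm\"uller space.
\item[(Q2)] Quasiconformal maps fixing $0,1,\infty$ tend to the identity,
  uniformly on the sphere, as their dilatation tends to $1$. By H\"older
  continuity, for $x,x'\in[0,2]$,
  \[
   |x-x'|^{1+\delta}\ll|w_u(x)-w_u(x')|\ll|x-x'|^{1-\delta}.
  \]
\item[(Q3)] Let $u\in2U$. A $\Gamma_u$-invariant Beltrami coefficient $\mu$
  with $\|\mu\|_\infty\leq1$ defines a tangent vector $\dot u\in\R^D$ with
  $|\dot u|\ll1$. For real $x$, and with $\mathrm dA$ the Euclidean area,
  \[
   \partial_{\dot u}w_u(x)=-\frac2\pi\re\int_\HH\mu(z)\,R(z,w_u(x))\dd A(z),
  \]
  where
  \[
   R(z,t)=\frac{t(t-1)}{z(z-1)(z-t)}=\frac1{z-t}-\frac1z-\frac t{z(z-1)}.
  \]
\end{itemize}

For $h\in G$, let $h_u$ be the M\"obius map that agrees with $w_u\circ h$ at
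$0,1,\infty$. Then
\[
 a(x,y)_u=a(w_u(x),y_u),\qquad\text{where }y_u=w_u(x+y)-w_u(x).
\]
For $\gamma\in\Gamma$ we have $\gamma_u=w_u\gamma w_u^{-1}$ and
$(\gamma h)_u=\gamma_uh_u$. For real $u$, the map $h\mapsto h_u$ is a
homeomorphism of $G$. Let $B=\{b\in G:\dist(bi,i)\leq2\}$.

\begin{lemm}\label{lemm:frames}
\begin{enumerate}
\item As $u\to0$, we have $h_u^{-1}w_uh\to\mathrm{id}$ uniformly on the sphere,
  and $h_u^{-1}(hb)_u\to b$ uniformly for $b$ in a compact subset of $G$. Both
  limits are uniform in $h\in G$.
\item For $u\in2U$, the distances $\dist(hi,h'i)$ and $\dist(h_ui,h'_ui)$
  differ by at most $1$ whenever one of them is at most $L$.
\item For $u\in2U$ and any measurable $H\geq0$ on $\Gamma_u\backslash G$,
  \[
   \int_{\Gamma_u\backslash G}H\,\omega_{\Gamma_u}^{1/2}\ll
   \int_{\Gamma\backslash G}\int_BH(h_ub)\,\omega_\Gamma(h)^{1/2}\dd b\dd h.
  \]
\end{enumerate}
\end{lemm}

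\begin{proof}
The map $w=h_u^{-1}w_uh$ fixes $0,1,\infty$ and has the same dilatation as
$w_u$. Moreover, $h_u^{-1}(hb)_u$ agrees with $w\circ b$ at these three points.
So (1) follows from (Q2). Applying this argument to both $w_u$ and $w_u^{-1}$
gives (2) when $\rho$ is small.

For (3), unfolding shows that for any $H'\geq0$ on $\Gamma_u\backslash G$,
\[
 \int_{\Gamma\backslash G}\int_BH'(h_ub)\dd b\dd h
 =\int_{\Gamma_u\backslash G}H'(h')\,
 \mathrm{vol}\{h\in G:\dist(h_ui,h'i)\leq2\}\dd h'.
\]
By (2), this volume is bounded below by an absolute constant. We take
$H'=H\omega_{\Gamma_u}^{1/2}$. If $\gamma_u$ moves $h_ubi$ by at most $1$, then
it moves $h_ui$ by at most $5$, so $\gamma$ moves $hi$ by at most $6$. Hence
$\omega_{\Gamma_u}(h_ub)=O(\omega_\Gamma(h))$.
\end{proof}

\subsection{The exponential sum}\label{sec:sum}

The following estimate is the heart of the proof.

\begin{prop}\label{prop:sum}
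Let $d$ be a power of $2$ with $N^{-1-3\delta}\leq d\leq1$. Let $(x_l)$ be a
family of points of $[0,1)$, with at most $m$ of them in each dyadic interval
of length $d$. For $\alpha,\tau\in\R$ and $u\in2U$, let
\[
 F_l(\alpha,\tau,u)=\sum_{N\leq n<2N}b_{l,n}(u)\,
 e\big(n(\alpha-\tau w_u(x_l))\big).
\]
Assume that $|F_l|\leq1$, and that
$|\partial^\beta b_{l,n}|\leq C_\beta N^{3\delta|\beta|}$ for every multi-index
$\beta$. Then
\[
 \Big\|\sup_\alpha\Big|\sum_lF_l(\alpha,1,u)\Big|\,\Big\|_{L^{2q}(U)}
 \ll m\,d^{-1/2}N^{7\delta}.
\]
The implied constant and the lower bound on $N$ depend only on $X$, $L$ and the
$C_\beta$.
\end{prop}

The trivial bound is $m/d$, so this is square-root cancellation.

Fix a smooth compactly supported probability density $\chi(\tau,u)$ on
$\R/\Z\times(\frac12,2)\times2U$ that is bounded below for
$\tau\in[\frac34,\frac32]$ and $u\in U$. We denote by $\|\cdot\|$ the $L^{2q}$
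norm for this density. For a dyadic interval $I=[x,x+y)\subset[0,1)$, put
\[
 F_I=\sum_{x_l\in I}F_l,\qquad z_I=x+iy.
\]
We call $I$ \emph{thick} if $\dist(z_I,\gamma z_I)\geq27\log K$ for all
$\gamma\in\Gamma\setminus\{1\}$, and \emph{thin} otherwise. The
\emph{children} of $I$ are its $K$ dyadic subintervals of length $|I|/K$.

\subsubsection*{Thick intervals}

We first show that, in a thick interval, a phase containing an isolated point
is never stationary.

\begin{lemm}\label{lemm:grad}
Let $I$ be thick, and let $\xi_1,\dots,\xi_{2q}\in I$ satisfy
$|\xi_1-\xi_j|\geq|I|/K$ for all $j\geq2$. Let $\nu_j$ be real numbers with
$1\leq|\nu_j|\leq2$ and $\sum\nu_j=0$. Put $s(u)=\sum\nu_jw_u(\xi_j)$. Then
\[
 |s(u)|+|\nabla s(u)|\gg|I|^{1+2\delta}\qquad\text{for all }u\in2U.
\]
\end{lemm}

\begin{proof}
Write $I=[x,x+y)$ and $h=a(x,y)$, so that $h_u=a(x_u,y_u)$ with $x_u=w_u(x)$
and $0<y_u\leq1$. The points $t_j=h_u^{-1}w_u(\xi_j)$ lie in $[0,1]$. By
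Lemma~\ref{lemm:frames}(1), if $\rho$ is small, then $|t_1-t_j|\geq1/(2K)$ for
$j\geq2$. Since $\sum\nu_j=0$, we have
\begin{align*}
 \phi(z)&:=\sum_j\nu_jR(z,w_u(\xi_j))
   =\sum_j\frac{\nu_j}{z-w_u(\xi_j)}-\frac s{z(z-1)},\\
 \Theta(\zeta)&:=\sum_j\nu_jR(\zeta,t_j)
   =\sum_j\frac{\nu_j}{\zeta-t_j}-\frac{s/y_u}{\zeta(\zeta-1)}.
\end{align*}
The difference $\phi(z)-y_u^{-1}\Theta(h_u^{-1}z)$ equals
$\frac s{(z-x_u)(z-x_u-y_u)}-\frac s{z(z-1)}$. Therefore
\begin{equation}\label{eq:diff}
 \int_\HH\big|\phi-y_u^{-1}\,\Theta\circ h_u^{-1}\big|\dd A
 =O\big(|s|\log(2/y_u)\big).
\end{equation}

We now locate the mass of $\Theta$. Let $\eta=1/(96qK)$, and let $\Delta$ be
the Euclidean disc of centre $t_1+2i\eta$ and radius $\eta$. On $\Delta$, the
term $\nu_1/(\zeta-t_1)$ has modulus at least $32qK$. The terms
$\nu_j/(\zeta-t_j)$ with $j\geq2$ contribute at most $16qK$ in total. Hence
\begin{equation}\label{eq:disc}
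 \int_\Delta|\Theta|\dd A\geq\frac\eta2-O\Big(\frac{|s|}{y_u}\Big).
\end{equation}
The disc $\Delta$ lies in the box
$Q=\{|\re\zeta|\leq K^4,\ K^{-4}\leq\im\zeta\leq K^4\}$. For $t\in[0,1]$, the
function $R(\cdot,t)$ has at most three poles, all simple and with residues at
most $1$ in modulus. It is $O(|\zeta|^{-3})$ for $|\zeta|\geq2$. As $q\leq K$
and $K$ is large, it follows that
\begin{equation}\label{eq:box}
 \int_{\HH\setminus Q}|\Theta|\dd A=O(qK^{-4}\log K)\leq\frac\eta4.
\end{equation}

Every point of $Q$ is within distance $13\log K$ of $i$. By thickness and
Lemma~\ref{lemm:frames}(2), every non-trivial element of $\Gamma_u$ moves
$h_ui$ by more than $26\log K$. So the $\Gamma_u$-translates of $h_uQ$ are
disjoint. We may therefore define a $\Gamma_u$-invariant Beltrami coefficient
$\mu$ that equals $(\overline\Theta/|\Theta|)\circ h_u^{-1}$ on $h_u\Delta$ and
vanishes outside the translates of this disc. It has norm $1$, and it vanishes
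on $h_u(Q\setminus\Delta)$. By \eqref{eq:diff}, \eqref{eq:disc}
and~\eqref{eq:box},
\[
 \re\int_\HH\mu\,\phi\dd A\geq\frac{\eta\,y_u}4-O\big(|s|\log(2/y_u)\big).
\]
By (Q3), the left side is $\ll|\nabla s|$. Thus
$|s|+|\nabla s|\gg y_u/\log(2/y_u)$, and we conclude with (Q2).
\end{proof}

\begin{lemm}\label{lemm:orth}
Let $I$ be thick with $|I|\geq N^{-1+6\delta}$, and let $\mathcal J$ be a set
of children of $I$. There is a constant $C'$, depending only on $X$, $L$ and
the $C_\beta$, such that
\[
 \Big\|\sum_{J\in\mathcal J}F_J\Big\|
 \leq4q\Big(\sum_{J\in\mathcal J}\|F_J\|^2\Big)^{1/2}+\frac{C'm}N.
\]
\end{lemm}

\begin{proof}
Splitting $\mathcal J$ in two, it suffices to prove the bound with $2q$ in
place of $4q$ when no two members of $\mathcal J$ are adjacent. Expand
\[
 \Big\|\sum_JF_J\Big\|^{2q}=\sum_{J_1,\dots,J_{2q}}\int\chi\,
 F_{J_1}\cdots F_{J_q}\,\overline{F_{J_{q+1}}\cdots F_{J_{2q}}}.
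\]

Consider first the tuples in which no interval occurs exactly once. We group
them according to the partition of $\{1,\dots,2q\}$ that they induce. Since
$\sum|F_J|^r\leq(\sum|F_J|^2)^{r/2}$ for $r\geq2$, they contribute at most
\[
 (2q)^{2q}\int\chi\Big(\sum_J|F_J|^2\Big)^q
 \leq(2q)^{2q}\Big(\sum_J\|F_J\|^2\Big)^q.
\]

In the remaining tuples, expand each $F_J$ over $l$ and $n$. This produces at
most $(mN^3)^{2q}$ integrals. Each one has frequencies $n_j$ and points
$\xi_j\in J_j$. Put $\nu_j=n_j/N$ for $j\leq q$ and $\nu_j=-n_j/N$ for $j>q$.
The integral over $\alpha$ vanishes unless $\sum\nu_j=0$. In that case we are
left with
\[
 \int b(\tau,u)\,e(-N\Phi)\dd\tau\dd u,\qquad\Phi=\tau s(u),
\]
where $b$ has compact support and $|\partial^\beta b|\ll N^{3\delta|\beta|}$.

One of the points $\xi_j$ is at distance at least $|I|/K$ from all the others.
So Lemma~\ref{lemm:grad} gives $|\nabla\Phi|\gg|I|N^{-2\delta}$. On the complex
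ball, (Q2) and the relation $\sum\nu_j=0$ give $|s|\ll|I|^{1-\delta}$. By
Cauchy's estimates, every derivative of $\Phi$ is therefore $\ll|I|N^\delta$.
It follows that
\[
 \Big|\partial^\beta\frac{\nabla\Phi}{|\nabla\Phi|^2}\Big|
 \ll|I|^{-1}N^{2\delta+3\delta|\beta|}.
\]
Each integration by parts along this vector field gains a factor
$N^{5\delta}/(N|I|)\leq N^{-\delta}$. After enough of them, each integral is
$\ll N^{-8q}$, so their sum is $\ll(m/N)^{2q}$.
\end{proof}

\subsubsection*{Thin intervals}

Let $I$ be thick. A dyadic interval $J\subset I$ with $|J|\leq|I|/K$ is called
\emph{trapped} if every dyadic interval $J'\supseteq J$ with $|J'|\leq|I|/K$ is
thin.

\begin{lemm}\label{lemm:thin}
The number of trapped intervals of length $2^{-j}|I|$ is $O(2^{j/2})$.
\end{lemm}

\begin{proof}
For each trapped $J$, choose $\gamma_J\neq1$ that moves $z_J$ by less than
$27\log K$. If $J$ is a child of $I$, then $\dist(z_I,z_J)\leq2\log K$, so
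$\gamma_J$ moves $z_I$ by at most $L$. As $X$ is $L$-tangle-free, the elements
attached to the trapped children lie in one cyclic group.

If $J$ and $J'$ are trapped and $J$ is a half of $J'$, then
$\dist(z_J,z_{J'})\leq1$. So $\gamma_J$ and $\gamma_{J'}$ also lie in a common
cyclic group. Each non-trivial element of $\Gamma$ belongs to a unique maximal
cyclic subgroup. By induction, all the $\gamma_J$ are therefore powers of a
single element $\gamma$. A non-zero power of $\gamma$ moves each point at least
as far as $\gamma$ does, so
\[
 \dist(z_J,\gamma z_J)<27\log K\leq\dist(z_I,\gamma z_I)
\]
for every trapped $J$.

Rescale so that $I=[0,1)$ and $z_I=i$. There is a polynomial $S$ of degree at
most $2$, vanishing at the finite fixed points of $\gamma$, such that
$2\sinh(\frac12\dist(z,\gamma z))=|S(z)|/\im z$. If $J$ is trapped and has
length $2^{-j}$, we obtain $|S(z_J)|<2^{-j}|S(i)|$. Hence some root $\zeta$ of
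$S$ satisfies $|z_J-\zeta|<2^{-j/2}|i-\zeta|$.

Since $2^{-j/2}\leq\frac12$ and $|i-z_J|\leq2$, this forces $|i-\zeta|\leq4$.
So $z_J$ lies in one of at most two fixed discs of radius $4\cdot2^{-j/2}$, and
the lemma follows.
\end{proof}

\subsubsection*{Induction on scales}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
Let $\ell$ be the smallest power of $2$ that is at least
$\max(d,N^{-1+6\delta})$, and put $A=md^{-1}(K\ell)^{\frac12-\delta}$. We claim
that
\begin{equation}\label{eq:ind}
 \|F_I\|\leq A\,|I|^{\frac12+\delta}
\end{equation}
whenever $\ell\leq|I|<K\ell$, and whenever $I$ is thick and $|I|\geq K\ell$. In
the first case, this follows from the trivial bound $\|F_I\|\leq m|I|/d$. In
the second case we argue by induction on $|I|$.

By Lemma~\ref{lemm:orth} and the induction hypothesis, the sum over the thick
children of $I$ has norm at most
\[
 4q\,K^{-\delta}A\,|I|^{\frac12+\delta}+C'm/N.
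\]
We bisect the thin children repeatedly, and stop at any interval that is thick
or has length $\ell$. Each final interval satisfies \eqref{eq:ind}, and is
either trapped or a half of a trapped interval. By Lemma~\ref{lemm:thin} and
the triangle inequality, the sum over the thin children has norm
\[
 O\Big(A\,|I|^{\frac12+\delta}\sum_{2^j\geq K}2^{j/2}\,2^{-j(\frac12+\delta)}\Big)
 =O\big(\delta^{-1}K^{-\delta}A\,|I|^{\frac12+\delta}\big).
\]
The constant here is absolute. By \eqref{eq:par}, if $L_0$ is large, the two
main terms add up to at most $\frac12A|I|^{\frac12+\delta}$. Since
$A|I|^{\frac12+\delta}\geq m$, the term $C'm/N$ is absorbed when $N$ is large.
This proves \eqref{eq:ind}.

Next, every interval $I$ of length $K^{-14}$ is thick. Indeed, the map
$z\mapsto z+1$ moves $z_I$ by a distance between $28\log K$ and $L$. Any
element that moves $z_I$ less lies in a cyclic group together with this map,
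hence in $\Gamma_\infty$, and so is trivial. If $\ell\leq K^{-14}$, we sum
\eqref{eq:ind} over these intervals. As $\ell/d\leq2N^{9\delta}$ and
$\ell\geq1/N$, we get
\[
 \|F_{[0,1)}\|\ll A\ll m\,d^{-1/2}N^{6\delta}.
\]
If $\ell>K^{-14}$, then $d=\ell$ for large $N$, and this bound on
$\|F_{[0,1)}\|$ is trivial.

It remains to take the supremum over $\alpha$ and to set $\tau=1$. The gradient
of $F=F_{[0,1)}$ in $(\alpha,\tau)$ is $\ll mN^4$. If $|F(\alpha,1,u)|\geq m$,
then $|F|$ stays above half of this value on a disc of radius $\gg N^{-4}$
around $(\alpha,1)$. Therefore
\[
 \big\|\sup_\alpha|F(\alpha,1,u)|\,\big\|_{L^{2q}(U)}\ll m+N^{4/q}\|F\|.
\]
Since $4/q\leq\delta$, the proposition follows.
\end{proof}

\subsection{Summation over an orbit}\label{sec:orbit}

To apply Proposition~\ref{prop:sum}, we need to know how the points of an orbit
can cluster.

\begin{lemm}\label{lemm:orbit}
Let $h\in G$, and let $y_0\leq\frac12$ be a power of $2$. The points of
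$\Gamma hi$ in $[0,1)\times[y_0,2y_0)$ can be split into classes, indexed by
the powers of two $d\in[y_0,1]$, with the following property. Each interval of
length $d$ contains the real parts of $\ll(d\,\omega_\Gamma(h)/y_0)^{1/2}$
points of class $d$. Moreover, there are no such points unless
$\omega_\Gamma(h)\ll1/y_0$.
\end{lemm}

\begin{proof}
The cusp neighbourhoods bounded by horocycles of length $1$ are embedded and
disjoint. They lift to disjoint horoballs. One of these is $\{\im z>1\}$, and
the others are Euclidean discs of diameter at most $1$. If $hi$ lies in none of
them, the orbit is uniformly separated, and we put all its points in the class
$d=y_0$.

Otherwise $hi$ is at some height $Y>1$ in a cusp, and
$Y\asymp\omega_\Gamma(h)$. We give class $d$ to the points whose horoball has
diameter $d'\in[d,2d)$. In such a horoball, the orbit lies on a horocycle of
diameter $d'/Y$, with spacing $1/Y$ in arc length. This horocycle reaches
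height $y_0$ only if $d'\geq Yy_0$, which implies $d\geq y_0$ and $Y\leq1/y_0$.
Its part above that height has length $2(d'/(Yy_0)-1)^{1/2}$, so it carries
$O((dY/y_0)^{1/2})$ points.

Finally, disjoint horoballs of diameter at least $d$ have base points at least
$d$ apart. So only $O(1)$ horoballs of class $d$ contribute to a given interval
of length $d$.
\end{proof}

For $\psi$ and $P$ as in \eqref{eq:unfold}, define
\[
 \mathcal R_P(u)=\int_{\Gamma\backslash G}\int_B
 \sup_\alpha\big|\Pi_\alpha^{\Gamma_u}(h_ub)\big|\;
 \omega_\Gamma(h)^{1/2}\dd b\dd h.
\]

\begin{prop}\label{prop:poincare}
We have $\|\mathcal R_P\|_{L^{2q}(U)}\ll N^{9\delta}$. The implied constant and
the lower bound on $N$ depend only on $X$, $L$ and $\psi$.
\end{prop}

\begin{proof}
Fix $h\in G$ and $b\in B$. Then $\Pi_\alpha^{\Gamma_u}(h_ub)$ is the sum of
$\Psi_\alpha(h'_ub)$ over the elements $h'=a(x,y)k$ of $\Gamma h$ with
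$x\in[0,1)$.

By Lemma~\ref{lemm:frames}(1), $a(x,y)_u^{-1}h'_ub$ is a holomorphic function
of $u$ that stays uniformly close to $kb$. For $u\in2U$, write it as
$a(x',y')k'$. By Cauchy's estimates, the functions $x'$, $\log y'$ and $k'$ are
uniformly bounded, and so is each of their derivatives. With $T=Ny_u$, we
obtain
\begin{equation}\label{eq:term}
 \Psi_\alpha(h'_ub)=N^{-1/2}\sum_nb_n(u)\,e\big(n(\alpha-w_u(x))\big),
\end{equation}
where
\[
 b_n(u)=c(n)\sqrt{Ty'}\;\psi\Big(\frac nNTy',k'\Big)\,e\Big(-\frac nNTx'\Big).
\]

We check the hypotheses of Proposition~\ref{prop:sum}. The amplitudes $b_n$
vanish unless $T\asymp1$. We keep only those $h'$ for which they are non-zero
at some $u\in2U$. For these $h'$, and for $N$ large, (Q1) and (Q2) give
\[
 N^{-1-2\delta}\leq y\leq N^{-1+\delta}.
\]
By (Q2) again, $|T|\ll N^{2\delta}$ on the complex ball. Since $|c(n)|\leq1$,
Cauchy's estimates and the chain rule give
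$|\partial^\beta b_n|\ll N^{2\delta|\beta|}$. Moreover, Fourier inversion in
the first variable of $\psi$ shows that, for all $t>0$ and $\alpha'\in\R$,
\[
 \sum_nc(n)\,\psi(nt,k')\,e(n\alpha')
 =\int_\R\widehat\psi(\xi,k')\,P(\alpha'+\xi t)\dd\xi\ll1.
\]
So, after division by a constant, the sum in \eqref{eq:term} is the value at
$\tau=1$ of a function $F_l$ of the required kind, with $x_l=x$.

We split the terms according to the dyadic size $y_0$ of $y$, and then into the
classes of Lemma~\ref{lemm:orbit}. There are $O(\log^2N)$ classes in all.
Applying Proposition~\ref{prop:sum} to each of them gives
\[
 \big\|\sup_\alpha|\Pi_\alpha^{\Gamma_u}(h_ub)|\,\big\|_{L^{2q}(U)}
 \ll N^{-\frac12}\big(\omega_\Gamma(h)N^{1+2\delta}\big)^{\frac12}
 N^{7\delta}\log^2N
 =\omega_\Gamma(h)^{\frac12}N^{8\delta}\log^2N.
\]
The left side vanishes unless $\omega_\Gamma(h)\ll N^2$. The integral of
$\omega_\Gamma$ over this part of $\Gamma\backslash G$ is $\ll\log N$. We
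conclude by Minkowski's integral inequality.
\end{proof}

\subsection{End of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{theo:transfer}]
Cut each $P_j$ into blocks with frequencies in $[N,2N)$, where $N$ runs over
the powers of $2$. Each block is the convolution of $P_j$ with a shifted
Dirichlet kernel, so its sup norm is $O(\|P_j\|_\infty\log2N)$. We discard the
zero blocks, and let $P_{j,N}$ be the block divided by its sup norm.

Fix $\psi$. By Proposition~\ref{prop:poincare}, the function
\[
 \sum_{j\geq1}\ \sum_{N\text{ large}}j^{-2}
 \big(N^{-10\delta}\,\mathcal R_{P_{j,N}}(u)\big)^{2q}
\]
is integrable on $U$. Hence, for almost every $u\in U$,
\begin{equation}\label{eq:ae}
 \mathcal R_{P_{j,N}}(u)\ll j^{1/q}N^{10\delta}
 \qquad\text{for all $j$ and all large $N$},
\end{equation}
with a constant that depends on $u$. We may assume that \eqref{eq:ae} holds for
every $\psi$ in a countable dense subset of $C_c^\infty$.

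Let $f$ be any form on $\Gamma_u\backslash\HH$. Choose $\psi$ in this subset
such that $\int W\psi\,y^{-3/2}\dd y\dd k\neq0$. By \eqref{eq:unfold},
Lemma~\ref{lemm:frames}(3) and \eqref{eq:ae}, for large $N$,
\[
 \sup_\alpha\Big|\sum_{N\leq n<2N}c_j(n)\,\lambda_f(n)\,e(n\alpha)\Big|
 \ll j^{1/q}N^{10\delta}\,\|P_j\|_\infty\log2N.
\]
For the finitely many other values of $N$, this bound is trivial because
$|c_j(n)|\leq\|P_j\|_\infty$. Summing over $N\leq N_j$ gives the estimate of
the theorem at the chosen cusp, with the exponent $11\delta\leq\theta$.

We intersect the neighbourhoods obtained for the $p$ cusps. The last assertion
of the theorem follows because countably many such neighbourhoods cover the set
of $L$-tangle-free surfaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:ram}]
Take $L=\frac14\log g$. By Proposition~\ref{prop:tf}, a random surface is
$L$-tangle-free with probability $1-O_p(g^{-1/3})$. We apply
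Theorem~\ref{theo:transfer} to $P_j(\alpha)=e(j\alpha)$, and obtain
$\lambda_f(j)\ll j^{2\theta}$ with $\theta=O(\log\log g/\log g)$.
\end{proof}

\section{Proof of Corollaries~\ref{coro:primes} and~\ref{coro:L}}
\label{sec:coro}

\begin{proof}[Proof of Corollary~\ref{coro:primes}]
We use the classical bound for cusp forms
\begin{equation}\label{eq:wilton}
 \sup_\alpha\Big|\sum_{n\leq x}\lambda_f(n)\,e(n\alpha)\Big|\ll\sqrt x\,\log2x.
\end{equation}
To recall its proof, choose $y_1$ such that $W$ does not vanish for
$y\in[y_1,2y_1]$. Convolve the bounded function
$\alpha\mapsto\varphi(a(\alpha,y_1/N))$ with shifted Dirichlet kernels, remove
the weight on $[N,2N)$ by partial summation, and sum over dyadic $N$.

Let $x\geq1$ be an integer, and let $P(\alpha)=\sum_{n\leq x}c(n)e(n\alpha)$.
Write $P=P'+P''$, where $P'$ equals $P$ on the set $\{|P|\leq x^{3/4}\}$ and
vanishes elsewhere. Let $P_x$ be the part of the Fourier series of $P'$ with
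frequencies in $[1,x]$. Then $\|P_x\|_\infty\ll x^{3/4}\log2x$. By
Theorem~\ref{theo:transfer} for the sequence $(P_x)$, the contribution of $P'$
to the sum in the corollary is $\ll x^{\frac34+2\theta}\log2x$.

The contribution of $P''$ is its convolution with the sum
in~\eqref{eq:wilton}. Since $\|P''\|_1\leq x^{-3/4}\|P\|_2^2\ll x^{1/4}$, this
contribution is $\ll x^{3/4}\log2x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:L}]
For integers $r\neq0$ and $1\leq x\leq|r|^{4/3}$, consider the polynomial
$\sum_{n\leq x}n^{-ir}e(n\alpha)$. By van der Corput's second and third
derivative tests \cite[Theorems~5.9 and~5.11]{Ti}, the sum over any subinterval
of $[N,2N)$ is, uniformly in $\alpha$,
\[
 O\Big(\min\big(|r|^{\frac12}+N|r|^{-\frac12},\;
 N^{\frac12}|r|^{\frac16}+N|r|^{-\frac16}\big)\Big).
\]
We use the first bound when $N\geq|r|^{2/3}$ and the second one otherwise. This
shows that the polynomial has sup norm $O(x^{1/2}|r|^{1/6})$.

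List these polynomials in order of increasing $|r|$, so that
$jN_j=O(|r|^4)$. By Theorem~\ref{theo:transfer}, on almost every
$L$-tangle-free surface and at every cusp,
\begin{equation}\label{eq:twist}
 \sup_\alpha\Big|\sum_{n\leq x}\lambda_f(n)\,n^{-ir}e(n\alpha)\Big|
 \ll x^{\frac12}|r|^{\frac16+4\theta}\qquad\text{for }x\leq|r|^{4/3}.
\end{equation}
Because of the supremum, this estimate is unaffected by the translation that
places a parabolic fixed point at $0$.

Let $\lambda_f^*(n)$ be the coefficients of $f$ at the cusp $0$. Hecke's
functional equation relates $\mathcal L(s,f)$ to the series formed with the
$\lambda_f^*(n)$, evaluated at $1-s$. For $|t|\geq2$, it gives
\[
 \mathcal L(\tfrac12+it,f)
 =\sum_n\frac{\lambda_f(n)}{n^{\frac12+it}}V_t(n)
 +\sum_n\frac{\lambda_f^*(n)}{n^{\frac12-it}}V_t^*(n),
\]
where both weights satisfy $|V(x)|+x|V'(x)|\ll_A(1+x/|t|)^{-A}$ for every $A$.
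This is \cite[Theorem~5.3 and Proposition~5.4]{IK}, whose proofs do not use an
Euler product.

The terms with $n>\frac12|t|^{4/3}$ are negligible. For the other terms, we
apply partial summation and \eqref{eq:twist}, taking for $r$ the integer
nearest to $t$ in the first sum and to $-t$ in the second. The result is
$\ll|t|^{\frac16+4\theta}\log|t|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ah} L.~Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed.,
Amer. Math. Soc., 2006.

\bibitem{AB} L.~Ahlfors and L.~Bers, Riemann's mapping theorem for variable
metrics, \emph{Ann. of Math.} 72 (1960).

\bibitem{BR} J.~Bernstein and A.~Reznikov, Analytic continuation of
representations and estimates of automorphic forms, \emph{Ann. of Math.} 150
(1999).

\bibitem{BD} J.~Bourgain and C.~Demeter, The proof of the $l^2$ decoupling
conjecture, \emph{Ann. of Math.} 182 (2015).

\bibitem{De} P.~Deligne, La conjecture de Weil I, \emph{Publ. Math. IH\'ES} 43
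(1974).

\bibitem{Pre} \emph{Estimates of Fourier coefficients of integral and
half-integral weight cusp forms associated to cofinite Fuchsian subgroups},
preprint, arXiv:1808.05416.

\bibitem{Go1} A.~Good, Cusp forms and eigenfunctions of the Laplacian,
\emph{Math. Ann.} 255 (1981).

\bibitem{Go2} A.~Good, The square mean of Dirichlet series associated with cusp
forms, \emph{Mathematika} 29 (1982).

\bibitem{HMSS} R.~Holowinsky, R.~Munshi, P.~Sharma and J.~Streipel, Sub-Weyl
bound for $GL(2)$ via trivial delta, arXiv:2503.00656.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer.
Math. Soc., 2004.

\bibitem{KS} H.~Kim and P.~Sarnak, Refined estimates towards the Ramanujan and
Selberg conjectures, appendix to an article of H.~Kim, \emph{J. Amer. Math.
Soc.} 16 (2003).

\bibitem{LS} E.~Le~Masson and T.~Sahlsten, Quantum ergodicity and
Benjamini--Schramm convergence of hyperbolic surfaces, \emph{Duke Math. J.} 166
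(2017).

\bibitem{Mi1} M.~Mirzakhani, Simple geodesics and Weil--Petersson volumes of
moduli spaces of bordered Riemann surfaces, \emph{Invent. Math.} 167 (2007).

\bibitem{Mi2} M.~Mirzakhani, Growth of Weil--Petersson volumes and random
hyperbolic surfaces of large genus, \emph{J. Differential Geom.} 94 (2013).

\bibitem{MZ} M.~Mirzakhani and P.~Zograf, Towards large genus asymptotics of
intersection numbers on moduli spaces of curves, \emph{Geom. Funct. Anal.} 25
(2015).

\bibitem{Mo} L.~Monk, Benjamini--Schramm convergence and spectra of random
hyperbolic surfaces of high genus, \emph{Anal. PDE} 15 (2022).

\bibitem{MT} L.~Monk and J.~Thomas, The tangle-free hypothesis on random
hyperbolic surfaces, \emph{Int. Math. Res. Not.} (2022).

\bibitem{Mu} G.~Mui\'c, On a construction of certain classes of cuspidal
automorphic forms via Poincar\'e series, \emph{Math. Ann.} 343 (2009).

\bibitem{Pe} Y.~Petridis, On squares of eigenfunctions for the hyperbolic plane
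and a new bound on certain $L$-series, \emph{Int. Math. Res. Not.} (1995).

\bibitem{Pi} L.~Pierce, On superorthogonality, \emph{J. Geom. Anal.} 31 (2021).

\bibitem{Sa} P.~Sarnak, Integrals of products of eigenfunctions, \emph{Int.
Math. Res. Not.} (1994).

\bibitem{Se} A.~Selberg, On the estimation of Fourier coefficients of modular
forms, \emph{Proc. Sympos. Pure Math.} 8 (1965).

\bibitem{Ti} E.~C.~Titchmarsh, \emph{The theory of the Riemann zeta-function},
2nd ed., Oxford Univ. Press, 1986.

\end{thebibliography}

\end{document}
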